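\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypo}[thm]{Hypothesis}
\setlist[enumerate]{label=\textnormal{(\alph*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Steady states of quantum Fermi--Pasta--Ulam--Tsingou chains, for arbitrary temperatures and couplings}
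\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a finite chain of quantum oscillators with fixed ends and polynomial springs of degree at least four, coupled to Caldeira--Leggett heat baths with Drude spectral densities. For all positive temperatures and all nonzero couplings, we show that the chain has a steady state which attracts every initial state in trace norm. All time correlation functions of bounded observables converge as well. No Markov approximation is made, no parameter is assumed small, and the potential need not be convex. This is a quantum counterpart of the existence and uniqueness theorems of Eckmann, Pillet, Rey-Bellet, Hairer and Thomas. The proof combines a semiclassical lower bound on spontaneous emission with a norm compactness theorem for states on the algebra of future observables. We give applications to networks of oscillators and to multiple wells.
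\end{abstract}

\section{Introduction}

A chain of anharmonic oscillators between two heat baths is the standard microscopic model of heat conduction in an insulator. Any theory of transport in this model presupposes that it settles into a steady state, which is the first of the mathematical problems listed in \cite{BLR}. In the quantum version, the oscillators have the Hamiltonian
$$H=\tfrac12|p|^2+V(q)\qquad\text{in}\qquad\cH_S=L^2(\R^d),$$
and the baths are free Bose fields, coupled linearly as in \cite{FKM,CL}. Formally, the total Hamiltonian is
\begin{align}\label{eq:CL}
H+\sum_{b\in B}\int_0^\infty\Big(\omega\,c_b^*(\omega)c_b(\omega)+\sqrt{J_b(\omega)}\,q_b\big(c_b(\omega)+c_b^*(\omega)\big)\Big)d\omega .
\end{align}
Here $B$ is a finite nonempty set of baths, $J_b$ is the spectral density of bath $b$, and $q_b$ is the one among $q_1,\ldots,q_d$ to which it is attached. The usual quadratic counterterm may be included in $V$. At time zero, bath $b$ is thermal at inverse temperature $\beta_b$. About the reduced density matrix $\rho(t)$ of the oscillators one asks:
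\begin{enumerate}
\item[Q1.] Do the baths prevent probability from escaping to infinite energy?
\item[Q2.] Does $\rho(t)$ converge as $t\to\infty$?
\item[Q3.] Is the limit independent of the initial state?
\end{enumerate}

For classical chains these questions were answered by Eckmann, Pillet and Rey-Bellet \cite{EPR,EPR2} when $V$ is quadratic at infinity. Faster growth was treated by Eckmann and Hairer \cite{EH} and by Rey-Bellet and Thomas \cite{RBT}, and networks in \cite{CEHR}. These works study a finite-dimensional diffusion, to which the classical dynamics reduces for rational spectral densities such as the Drude density
\begin{align}\label{eq:Drude}
J_b(\omega)=\frac{\lambda_b^2\,\omega}{\omega^2+\omega_b^2}\qquad(\lambda_b\neq0,~\omega_b>0).
\end{align}
That reduction is lost upon quantisation, because the power spectrum of the noise acquires a Planck factor.

The quantum problem goes back to Benguria and Kac \cite{BK} in the case of one bath. Harmonic systems can be solved explicitly, see e.g.\ \cite{DSH}. Small bounded perturbations of them have been treated by Dyson series \cite{Maassen,FL,Koe,MB}. As Maassen and Botvich point out in their recent paper \cite{MB}, this method does not even reach perturbations that break the convexity of the potential. With several temperatures, steady states have been constructed for systems with finitely many levels at small coupling \cite{JP02,MMS}. The quantum Fermi--Pasta--Ulam--Tsingou (FPUT) chain has been studied in formal perturbation theory \cite{YHJH}. For that chain we know of no earlier answer to Q1--Q3 at unequal temperatures, however small the anharmonicity. Our first result answers all three.

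\begin{thm}\label{thm:chain}
Let $U$ be a real polynomial of even degree $k\geq4$ with positive leading coefficient. Let $V_1,\ldots,V_d$ be real polynomials of degree at most $k$ whose coefficients of degree $k$ are nonnegative, and put
$$V(q)=\sum_{j=0}^dU(q_{j+1}-q_j)+\sum_{j=1}^dV_j(q_j),\qquad q_0=q_{d+1}=0 .$$
Attach baths with spectral densities \eqref{eq:Drude} and arbitrary positive temperatures to $q_1$ and $q_d$. Then there is a faithful density matrix $\rho_\infty$, with $\Tr(\rho_\infty|q|^2)<\infty$, such that
$$\lim_{t\to\infty}\|\rho(t)-\rho_\infty\|_1=0\qquad\text{for every initial density matrix }\rho(0).$$
\end{thm}

The FPUT chain is the case $k=4$. Theorem \ref{thm:chain} is an instance of the following criterion. We call the system \emph{irreducible} if the only bounded operators on $\cH_S$ commuting with $H$ and with all $q_b$, $b\in B$, are the scalars.

\begin{thm}\label{thm:general}
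Let $V$ be a real polynomial of degree $k\geq4$ whose homogeneous part $V_\infty$ of degree $k$ is positive away from the origin. Suppose that $x=0$ is the only solution of $\ddot x=-\nabla V_\infty(x)$ for which all $x_b$, $b\in B$, are constant. Let the baths have positive temperatures and spectral densities \eqref{eq:Drude}, or more generally as in Hypothesis \ref{hypo}. Then the conclusion of Theorem \ref{thm:chain} holds if and only if the system is irreducible.
\end{thm}

We derive this from Theorem \ref{thm:main}, which gives norm convergence on an algebra containing all future observables of the oscillators, and allows initial correlations with the baths. In particular we obtain a nonequilibrium steady state in the sense of Ruelle \cite{Ruelle}.

\paragraph{Dissipation at high energy}
The main difficulty is Q1. There is no It\^o formula to bound the power supplied by the noise, and no Markov generator to apply to a Lyapunov function. We use the commutation relations of the outgoing field instead. They force absorption and stimulated emission to cancel to leading order, so that conservation of energy bounds the spontaneous emission from above. On the other hand, at energy $E$ the coordinates $q_b$ oscillate with amplitude $E^{1/k}$ and frequency $E^{1/2-1/k}$, and we prove that they then radiate a power of order $E^{2/k}$. The scaling is the one of \cite{RBT}, which here is also a semiclassical limit. Passing from classical trajectories to an estimate on waves is an idea from geometric control theory \cite{BaLeRa}.

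\paragraph{Convergence}
As a substitute for the Markov property we enlarge the system by the future of the noise. A related device is used for classical non-Markovian equations in \cite{HO}. The dynamics becomes a semigroup of endomorphisms of a von Neumann algebra, and we show that the orbits of normal states are relatively compact in norm. It then suffices to exclude nontrivial eigenoperators, which we do by shifting the noise by classical forces.

We obtain no rate of convergence, and we do not study the heat current. The assumptions of Theorem \ref{thm:general} exclude long chains whose pinning grows faster than the springs. They also exclude chains with free ends and pinning of degree less than $k$, which are covered classically by \cite{CEHR}.

\paragraph{Outline}
Section \ref{sec:prel} defines the model. Section \ref{sec:diss} proves the dissipation estimate, Section \ref{sec:comp} the compactness of orbits, and Section \ref{sec:steady} the convergence. Section \ref{sec:appl} verifies the hypotheses in examples. The dynamics is constructed in the appendix.

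\section{Preliminaries}\label{sec:prel}

\paragraph{Notation}
Inner products are antilinear in the first argument. We write $\br{x}=(1+|x|^2)^{1/2}$ and $\hat f(\omega)=\int e^{i\omega t}f(t)\,dt$, and $f_s=f(\cdot-s)$ for translates of a test function. The sesquilinear form of an operator $A$ is $A[\Phi,\Psi]$, and $A[\Psi]=A[\Psi,\Psi]$. The momentum conjugate to $q_b$ is $p_b$. Several baths may be attached to the same coordinate. The following is assumed in Sections \ref{sec:prel}--\ref{sec:steady} and in the appendix.

\begin{hypo}\label{hypo}
The potential $V$ is as in Theorem \ref{thm:general}. For each $b\in B$ we have $0<\beta_b<\infty$ and $J_b(\omega)=\omega\gamma_b(\omega)$, where $\gamma_b$ is a smooth even function on $\R$ satisfying
$$\gamma_b(\omega)\geq c\br{\omega}^{-2},\qquad|\gamma_b^{(m)}(\omega)|\leq C_m\br{\omega}^{-2-m}\qquad(m\geq0)$$
for positive constants $c,C_m$.
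\end{hypo}

Adding a constant to $V$, we may assume that $V\geq1$ and $V(q)\geq c\br{q}^k$.

\subsection{The thermal noise}

We use the Araki--Woods representation \cite{AW} in the form given in \cite{JP96}. Let $\cF$ be the bosonic Fock space over $\fh=\bigoplus_{b\in B}L^2(\R,d\omega)$, with vacuum $\Omega$, and let $\cH=\cH_S\otimes\cF$. For $v\in\fh$ put
$$a(v)=\sum_b\int\overline{v_b(\omega)}a_b(\omega)\,d\omega,\qquad\phi(v)=a(v)+a^*(v),\qquad W(v)=e^{i\phi(v)}.$$
Then
\begin{align}\label{eq:Weyl}
W(v)^*W(w)W(v)=e^{2i\im\br{v,w}}W(w),\qquad W(v)^*a_b(\omega)W(v)=a_b(\omega)+iv_b(\omega).
\end{align}
The free dynamics is $\sigma_t(X)=e^{itL}Xe^{-itL}$, where $L=d\Gamma(\omega)$. The form factors are
$$g_b(\omega)=\Big(\frac{J_b(\omega)}{1-e^{-\beta_b\omega}}\Big)^{1/2}\qquad(\omega\in\R),$$
placed in the $b$-th component. Each $g_b$ is smooth and strictly positive, decays exponentially at $-\infty$, and satisfies
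\begin{align}\label{eq:g}
\begin{gathered}
|g_b^{(m)}(\omega)|\leq C_m\br{\omega}^{-1/2-m},\\
g_b(\omega)^2-g_b(-\omega)^2=J_b(\omega),\qquad g_b(\omega)^2+g_b(-\omega)^2\geq c\br{\omega}^{-1}.
\end{gathered}
\end{align}
In the state $\Omega$, the operator-valued distribution $t\mapsto\phi(e^{it\omega}g_b)$ has the thermal correlation functions of the field multiplying $q_b$ in \eqref{eq:CL}. Smearing with $f\in L^2(\R;\R^B)$ gives $\phi(\iota f)$, where $(\iota f)_b=\hat f_bg_b$. For an interval $I$ we define
$$\cR_I=\{W(\iota f):f\in L^2(I;\R^B)\}'',\qquad\cM_I=\cB(\cH_S)\mathbin{\bar\otimes}\cR_I,$$
so that $\sigma_t(\cM_I)=\cM_{I+t}$. We abbreviate $\cR=\cR_\R$, $\cM=\cM_\R$ and $\cM_+=\cM_{[0,\infty)}$.

For $h$ in the Sobolev space $H^{1/2}(\R;\R^B)$, define
$$(\kappa h)_b(\omega)=-\frac{i}{2\pi}\,\frac{g_b(\omega)\hat h_b(\omega)}{g_b(\omega)^2+g_b(-\omega)^2},\qquad\alpha_h(X)=W(\kappa h)^*XW(\kappa h).$$
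By \eqref{eq:g}, the map $\kappa$ is bounded from $H^{1/2}$ to $\fh$ and continuous on Schwartz space. The automorphism $\alpha_h$ adds the classical force $h$ to the noise.

\begin{lem}\label{lem:shift}
The following holds.
\begin{enumerate}
\item\label{shift:a} We have $\alpha_h(W(\iota f))=e^{i\int h\cdot f}W(\iota f)$. Hence $\alpha_h$ preserves $\cM_I$, and its restriction to $\cM_I$ depends only on $h|_I$. For $v\in\fh$ and $X\in\cM$ we have $W(v)^*XW(v)=\alpha_h(X)$ with $h_b(t)=2\im\br{v,e^{it\omega}g_b}$.
\item\label{shift:b} If $X\in\cM_+$ is fixed by $\alpha_h$ for all $h\in C_c^\infty((0,\infty);\R^B)$, then $X\in\cB(\cH_S)\otimes1$.
\item\label{shift:c} The vector $\Omega$ is cyclic for $\cR'$. For every $h$ and $\eps>0$ there is $C$ such that
$$\|\alpha_{h_t}(X)\psi\otimes\Omega\|\leq C\|X\psi\otimes\Omega\|+\eps\|X\|\qquad(X\in\cM,~t\in\R,~\|\psi\|=1).$$
\end{enumerate}
\end{lem}
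\begin{proof}
Since $\re(\overline{\hat h_b}\hat f_b)$ is even, Plancherel's theorem gives $2\im\br{\kappa h,\iota f}=\int h\cdot f$. The function $h$ associated with $v$ lies in $H^{1/2}$ by \eqref{eq:g}, and satisfies $2\im\br{v,\iota f}=\int h\cdot f$. Thus \ref{shift:a} follows from \eqref{eq:Weyl}.

The operator $X$ in \ref{shift:b} is also fixed by forces supported in $(-\infty,0)$. As $C_c^\infty(\R\setminus\{0\})$ is dense in $H^{1/2}(\R)$, it is fixed by every $\alpha_h$. By \ref{shift:a} it commutes with all Weyl operators, and these act irreducibly on $\cF$.

If $f$ is real and $\hat f\in C_c^\infty(\R)$, then $W(\hat f/g_b)\in\cR'$ by \eqref{eq:Weyl}. The vectors $\hat f/g_b$ have dense complex span in $\fh$, so $\Omega$ is cyclic for $\cR'$. Choose $Y\in\cR'$ with $\|W(\kappa h)\Omega-Y\Omega\|\leq\eps$. Applying $e^{itL}$ gives $\|W(\kappa h_t)\Omega-\sigma_t(Y)\Omega\|\leq\eps$. Since $\sigma_t(Y)$ commutes with $X$, \ref{shift:c} holds with $C=\|Y\|$.
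\end{proof}

\subsection{The coupled dynamics}

Although $g_b\notin\fh$, the interaction is relatively form bounded. Let $N_0=H+d\Gamma(\br{\omega})$ and $\cQ=\dom N_0^{1/2}$. For $v=(v_b)_{b\in B}$ put
$$I_v[\Phi,\Psi]=\sum_b\big(\br{q_b\Phi,a(v_b)\Psi}+\br{a(v_b)\Phi,q_b\Psi}\big).$$
We have $\|a(v)\Psi\|\leq\|\br{\omega}^{-1/2}v\|\,N_0[\Psi]^{1/2}$ and $q_b^2\leq\delta H+C_\delta$ for all $\delta>0$. Therefore
\begin{align}\label{eq:relbound}
|I_v[\Psi]|\leq\|\br{\omega}^{-1/2}v\|\big(\delta N_0[\Psi]+C_\delta\|\Psi\|^2\big)\qquad(\delta>0).
\end{align}
So the form sum $N=N_0+I_g$ is self-adjoint with form domain $\cQ$, and by increasing the constant in $V$ we may assume $N\geq1$. Let $T=d\Gamma(\br{\omega}-\omega)$. The generator corresponding to \eqref{eq:CL} is given on $\cQ$ by the form
$$K=H+L+I_g=N-T .$$

\begin{prop}\label{prop:dyn}
The form $K$ defines an essentially self-adjoint operator on $\dom N$, whose closure we also call $K$. We have $\dom N\subseteq\dom T$ and $K+T=N$ on $\dom N$. Writing $\Psi_t=e^{-itK}\Psi$, the following holds.
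\begin{enumerate}
\item\label{dyn:a} The group $e^{-itK}$ is strongly continuous on $\cQ$. For $\Phi,\Psi\in\cQ$ we have $K[\Psi_t]=K[\Psi]$ and $\frac{d}{dt}\br{\Phi,\Psi_t}=-iK[\Phi,\Psi_t]$.
\item\label{dyn:b} For $t\geq0$, the unitary $U_t=e^{itL}e^{-itK}$ lies in $\cM_{[0,t+\delta]}$ for every $\delta>0$.
\item\label{dyn:c} For $\Psi\in\cQ$ put $Q_b(s)=e^{isK}q_b\Psi_s$ and $\hat Q_{b,t}(\omega)=\int_0^te^{i\omega s}Q_b(s)\,ds$. Then, for almost every $\omega$,
\begin{align}\label{eq:pull}
e^{it\omega}e^{itK}a_b(\omega)\Psi_t=a_b(\omega)\Psi-ig_b(\omega)\hat Q_{b,t}(\omega).
\end{align}
\end{enumerate}
\end{prop}

The proof is in the appendix, where we also show that $e^{-itK}$ is the strong limit of the groups with an ultraviolet cutoff. By \ref{dyn:b}, the Heisenberg evolution
$$\tau_t(X)=e^{itK}Xe^{-itK}=U_t^*\sigma_t(X)U_t$$
maps $\cM_+$ into itself for $t\geq0$. Moreover, $\sigma_t\alpha_h=\alpha_{h_t}\sigma_t$, and hence
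\begin{align}\label{eq:intertwine}
\tau_t\alpha_h=\alpha_{h_t}\tau_t\qquad\big(t\geq0,~h\in C_c^\infty((0,\infty);\R^B)\big),
\end{align}
because $\alpha_{h_t}$ fixes $U_t$. The reduced density matrix of the introduction is defined by
$$\Tr(\rho(t)A)=\Tr\big((\rho(0)\otimes|\Omega\rangle\langle\Omega|)\,\tau_t(A)\big)\qquad(A\in\cB(\cH_S)).$$

\section{Dissipation of energy}\label{sec:diss}

In this section we fix a unit vector $\Psi\in\cQ$. Constants may depend on $\Psi$, but never on time. We put
$$M_t=1+t+\sum_b\int_0^t\|Q_b(s)\|^2ds=1+t+\frac1{2\pi}\sum_b\int_\R\|\hat Q_{b,t}(\omega)\|^2d\omega .$$
This is finite by Proposition \ref{prop:dyn}\ref{dyn:a}, and our aim is to show that it grows linearly.

\subsection{An upper bound on the emission}

Positive frequencies of $\hat Q_{b,t}$ describe emission, and negative frequencies absorption. At bounded frequencies the two nearly balance.

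\begin{lem}\label{lem:balance}
Let $m\geq0$ be a continuous function on $\R$ vanishing at infinity. For every $\eps>0$ there is $C$ such that
$$\Big|\int m(\omega)\big(\|\hat Q_{b,t}(\omega)\|^2-\|\hat Q_{b,t}(-\omega)\|^2\big)d\omega\Big|\leq\eps M_t+C(1+t)\qquad(t\geq0).$$
\end{lem}
\begin{proof}
By uniform approximation we may assume $m=|\hat f|^2$ with $\hat f\in C_c^\infty(\R)$. Put
$$Q\{f\}=\int_0^t\overline{f(s)}Q_b(s)\,ds,\qquad w_f=\frac{\hat f}{2\pi g_b},\qquad A_f=e^{itK}a(e^{-it\omega}w_f)e^{-itK}.$$
By \eqref{eq:pull}, we have $A_f=a(w_f)-i\int_0^t\overline{f(s)}\,e^{isK}q_be^{-isK}ds$ on $\cQ$. Applying this identity and its adjoint with $\bar f$ in place of $f$ gives
$$A_{\bar f}\Psi=a(w_{\bar f})\Psi-iQ\{\bar f\},\qquad A_{\bar f}^*\Psi=a^*(w_{\bar f})\Psi+iQ\{f\}.$$
The canonical commutation relations say that $\|A_{\bar f}^*\Psi\|^2=\|A_{\bar f}\Psi\|^2+\|w_{\bar f}\|^2$. Hence
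\begin{align}\label{eq:ccr}
\big|\,\|Q\{f\}\|-\|Q\{\bar f\}\|\,\big|\leq C\|w_{\bar f}\|.
\end{align}
The right-hand side does not change when $f$ is translated. By Plancherel's theorem,
\begin{align}\label{eq:planch}
\int_\R\|Q\{f_y\}\|^2dy=\frac1{2\pi}\int_\R|\hat f(\omega)|^2\|\hat Q_{b,t}(\omega)\|^2d\omega,
\end{align}
and for $\bar f$ the same holds with $\hat Q_{b,t}(-\omega)$ on the right. We use \eqref{eq:ccr} for $y\in[-R,t+R]$ and Young's inequality for the remaining $y$. It follows that the square roots of the two integrals differ by at most
$$C(t+2R)^{1/2}+2\|f\|_{L^1(\{|s|>R\})}M_t^{1/2}.$$
Both square roots are at most $\|f\|_{L^1}M_t^{1/2}$, so the lemma follows on choosing $R$ large.
\end{proof}

\begin{prop}\label{prop:emission}
For every $\eps>0$ there is $C$ such that
$$H[\Psi_t]+\sum_b\int_1^\infty\|\hat Q_{b,t}(\omega)\|^2d\omega\leq\eps M_t+C(1+t)\qquad(t\geq0).$$
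\end{prop}
\begin{proof}
Conservation of $K$ reads
$$K[\Psi]=H[\Psi_t]+I_g[\Psi_t]+\sum_b\int\omega\|a_b(\omega)\Psi_t\|^2d\omega .$$
As $g_b^2\in L^2(\R)$, equation \eqref{eq:pull} gives $\|a(g_b)\Psi_t\|\leq CM_t^{1/2}$. Thus $|I_g[\Psi_t]|\leq\frac12H[\Psi_t]+\eps M_t+C$. As $\omega g_b^2$ is bounded and $\Psi\in\cQ$, equation \eqref{eq:pull} also gives
$$\int\omega\|a_b(\omega)\Psi_t\|^2d\omega\geq\int\omega g_b(\omega)^2\|\hat Q_{b,t}(\omega)\|^2d\omega-CM_t^{1/2}.$$
Let $m(\omega)=\omega g_b(-\omega)^21_{(0,\infty)}(\omega)$. By \eqref{eq:g}, the integral on the right equals
$$\int_0^\infty\omega J_b(\omega)\|\hat Q_{b,t}(\omega)\|^2d\omega+\int m(\omega)\big(\|\hat Q_{b,t}(\omega)\|^2-\|\hat Q_{b,t}(-\omega)\|^2\big)d\omega .$$
We conclude by Lemma \ref{lem:balance}, since $\omega J_b(\omega)\geq c>0$ on $[1,\infty)$.
\end{proof}

\subsection{Comparison with the isolated dynamics}

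We first regularise the coupling by a transformation of Pauli--Fierz type. Let
$$u_b=\frac{g_b}{1-i\omega},\qquad Z=\exp\Big(i\sum_bq_b\phi(u_b)\Big).$$
Conjugation by $Z$ fixes $q$ and $\phi(u_b)$. For each $b$ it adds $\phi(u_b)$ to $p_b$, and $iq_bu_b(\omega)$ to $a_b(\omega)$. Since $\br{\omega}^{1/2}u_b\in\fh$, both $Z$ and $Z^*$ are bounded on $\cQ$. Using $g_b+i\omega u_b=u_b$, we find the identity of forms
\begin{align}\label{eq:gauge}
Z^*KZ=\tilde H+\sum_b(p_b+q_b)\phi(u_b)+1\otimes\tilde L .
\end{align}
Here $\tilde L$ acts only on $\cF$, and $\tilde H=\frac12|p|^2+\tilde V$, where $\tilde V-V$ is a polynomial of degree at most two. By moving a constant into $\tilde L$ we arrange that $\tilde V\geq c\br{q}^k$. For an operator $A$ in $\cH_S$ we write
$$A^r=e^{ir\tilde H}Ae^{-ir\tilde H},\qquad\tilde\Psi_s=Z^*\Psi_s,\qquad X_A(s)=e^{isK}ZA\tilde\Psi_s .$$
In particular $X_{q_b}=Q_b$. Finally, let $\nu(s)=\sum_b\|\phi(u_b)\Psi_s\|$.

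\begin{lem}\label{lem:compare}
We have $\nu(t)^2+\int_0^t\nu(s)^2ds\leq CM_t$. If $\tilde HA\tilde H$ is bounded and $s,s+r\geq0$, then
$$\|X_A(s+r)-X_{A^r}(s)\|\leq\max_b\sup_{|y|\leq|r|}\|[p_b+q_b,A^y]\|\;\Big|\int_s^{s+r}\nu(y)\,dy\Big|.$$
\end{lem}
\begin{proof}
By \eqref{eq:pull},
$$\|a(u_b)\Psi_s\|\leq C+\int_0^s\big|\br{e^{i(s-y)\omega}u_b,g_b}\big|\,\|Q_b(y)\|\,dy.$$
The kernel is the Fourier transform of $\bar u_bg_b$, all of whose derivatives are integrable. It therefore lies in $L^1\cap L^2$, and the first claim follows from Young's inequality.

For the second, we use Proposition \ref{prop:dyn}\ref{dyn:a} and \eqref{eq:gauge}. Tested against vectors in $\cQ$, they give
$$\frac{d}{dy}X_{A^{r-y}}(s+y)=ie^{i(s+y)K}Z\sum_b[p_b+q_b,A^{r-y}]\,\phi(u_b)\tilde\Psi_{s+y}.$$
Integrate from $0$ to $r$.
\end{proof}

\subsection{A lower bound on the emission}

Fix $\chi\in C_c^\infty((\frac12,4))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[1,2]$. In this subsection, $E$ runs over $1,2,4,\ldots$. For $f\in C_c^\infty(\R)$ we set
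$$\chi_E=\chi(\tilde H/E),\qquad\omega_E=E^{1/2-1/k},\qquad f^E(r)=\omega_Ef(\omega_Er),\qquad D_{b,f,E}=\int\overline{f^E(r)}\,\chi_Eq_b^r\,dr .$$

\begin{lem}\label{lem:semi}
The following holds.
\begin{enumerate}
\item\label{semi:a} Let $A=\chi_Eq_b$ or $A=\chi_E^2q_b$. Then $\tilde HA\tilde H$ is bounded. For every $R>0$, the norms $\|[p_{b'}+q_{b'},A^r]\|$ are bounded uniformly in $b'\in B$, $E$, and $|r|\leq R/\omega_E$.
\item\label{semi:b} For every $\eps>0$ there are a finite set $F\subset C_c^\infty(\R)$ and constants $C,E_0$ such that
\begin{align}
\sum_{f\in F}\sum_{E\geq E_0}|\hat f(\omega/\omega_E)|^2&\leq C1_{[1,\infty)}(\omega)+\eps&&(\omega\in\R),\label{eq:mult}\\
E^{2/k}\chi_E^2&\leq\sum_b\sum_{f\in F}D_{b,f,E}^*D_{b,f,E}+CE^{-1}&&(E\geq E_0).\label{eq:obs}
\end{align}
\end{enumerate}
\end{lem}
\begin{proof}
Substitute $q=E^{1/k}x$ and put $\hbar=E^{-1/2-1/k}$. Then $p=-iE^{1/2}\hbar\nabla_x$, and $\tilde H/E$ becomes the semiclassical Weyl quantisation $P=\Op(\mathsf p_E)$ of
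$$\mathsf p_E(x,\xi)=\tfrac12|\xi|^2+E^{-1}\tilde V(E^{1/k}x).$$
Moreover, $e^{ir\tilde H/\omega_E}=e^{irP/\hbar}$. The coefficients of $\mathsf p_E$ converge to those of $\mathsf p_\infty=\frac12|\xi|^2+V_\infty(x)$, and $1+\mathsf p_E$ is comparable to $1+|\xi|^2+|x|^k$ uniformly in $E$. Let $\Phi_E^r$ be the Hamiltonian flow of $\mathsf p_E$.

By the functional calculus for elliptic symbols \cite[Theorem 8.7]{DS}, we have $\chi(P)=\Op(\chi(\mathsf p_E)+\hbar\mathsf r_E)$ with $\mathsf r_E$ bounded in Schwartz space. Write $O_*(\hbar)$ for an operator $Y$ with $\|(1+P)Y(1+P)\|\leq C\hbar$. For $|r|\leq R$, the symbols $\mathsf a_r=\chi(\mathsf p_E)\,x_b\circ\Phi_E^r$ form a bounded set in $C_c^\infty(\R^{2d})$. The composition formula gives
$$\chi(P)x_b=\Op(\mathsf a_0)+O_*(\hbar),\qquad\tfrac i\hbar[P,\Op(\mathsf a_r)]=\Op(\partial_r\mathsf a_r)+O_*(\hbar).$$
Integrating, we obtain Egorov's theorem in the form
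\begin{align}\label{eq:Egorov}
e^{irP/\hbar}\chi(P)x_be^{-irP/\hbar}=\Op(\mathsf a_r)+O_*(\hbar)\qquad(|r|\leq R).
\end{align}
The operators $x_j(1+P)^{-1}$ and $\hbar\partial_j(1+P)^{-1}$ are uniformly bounded. Hence the commutators of \eqref{eq:Egorov} with $x_j$ and $\hbar\partial_j$ have norm $O(\hbar)$. The same holds for $\chi^2$ in place of $\chi$. Undoing the scaling proves \ref{semi:a}.

For \ref{semi:b}, let $\Sigma=\{\frac18\leq\mathsf p_\infty\leq6\}$ and $z\in\Sigma$. By hypothesis, one of the bounded real functions $r\mapsto x_b(\Phi_\infty^rz)$ is not constant. The support of its Fourier transform is symmetric and is not contained in $\{0\}$. So there is a function $f$ with $\hat f\in C_c^\infty((0,\infty))$ for which $\ell_{b,f,\infty}(z)\neq0$, where
$$\ell_{b,f,E}=\int\overline{f(r)}\,x_b\circ\Phi_E^r\,dr .$$
By compactness of $\Sigma$, and after multiplying by constants, we get a finite set $F_0$ of such functions with $\sum_b\sum_{f\in F_0}|\ell_{b,f,\infty}|^2\geq3$ on $\Sigma$.

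Each $f_0\in F_0$ is the derivative of a Schwartz function. It is therefore a limit in Schwartz space of functions $f\in C_c^\infty(\R)$ with integral zero. Given $\delta>0$, replace each $f_0$ by such an $f$, so close that
$$|\hat f(\omega)-\hat f_0(\omega)|\leq\delta\min(|\omega|,|\omega|^{-1})$$
and that the resulting set $F$ satisfies $\sum_{b,f}|\ell_{b,f,\infty}|^2\geq2$ on $\Sigma$. The numbers $\omega_E$ grow geometrically. So, for $E_0$ large, the left-hand side of \eqref{eq:mult} is at most $C1_{[1,\infty)}+C\delta^2$, with $C$ independent of $\delta$.

For $E$ large, the set $\{\frac14\leq\mathsf p_E\leq5\}$ is contained in $\Sigma$. As the flows converge locally uniformly, $\ell_E:=\sum_{b,f}|\ell_{b,f,E}|^2\geq1$ on this set. Choose $\chi_1\in C_c^\infty((\frac14,5))$ with $0\leq\chi_1\leq1$ and $\chi_1\chi=\chi$. The symbols $\mathsf c_{b,f}=\chi_1(\mathsf p_E)\overline{\ell_{b,f,E}}/\ell_E$ are bounded in $C_c^\infty$ and have modulus at most $1$. Hence $\|\Op(\mathsf c_{b,f})\|\leq2$ for $E$ large \cite[Theorem 5.1]{Zw}. By \eqref{eq:Egorov},
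$$\chi(P)=E^{-1/k}\sum_{b,f}\Op(\mathsf c_{b,f})D_{b,f,E}+O(\hbar).$$
As $E^{1/k}\hbar=E^{-1/2}$, this gives \eqref{eq:obs} with a factor $C_0=8|B||F_0|$ in front of the sum. That factor does not depend on $\delta$. We remove it by multiplying the elements of $F$ by $\sqrt{C_0}$, and obtain \eqref{eq:mult} if $\delta$ was chosen small enough.
\end{proof}

Let $G=\sum_{j=1}^d(q_j^2+|p_j|^{4/k})$, a positive operator in $\cH_S$ with compact resolvent. The next theorem is the key to Q1.

\begin{thm}\label{thm:diss}
For every $\Psi\in\cQ$ there is $C$ such that $\int_0^tG[\Psi_s]\,ds\leq C(1+t)$ for all $t\geq0$.
\end{thm}
\begin{proof}
Let $t\geq2$ and $\mathcal E_t=\int_0^t\tilde H^{2/k}[\tilde\Psi_s]\,ds$. The function $y\mapsto y^{2/k}$ is operator monotone, so $G\leq C\tilde H^{2/k}$. In particular,
\begin{align}\label{eq:ME}
M_t\leq1+t+C_1\mathcal E_t .
\end{align}
Fix $\eps>0$ and take $F,E_0$ from Lemma \ref{lem:semi}\ref{semi:b}. Let the elements of $F$ be supported in $[-R,R]$, and increase $E_0$ so that $\omega_{E_0}\geq R$. For $b\in B$, $f\in F$, $E\geq E_0$ and $s\in[1,t-1]$, write $D=D_{b,f,E}$ and
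\begin{gather*}
Y_l=\int\overline{f^E(r)}\,X_{\chi_E^lq_b}(s+r)\,dr\quad(l=0,1,2),\\
\mu=\int|f^E(r)|\,\|Q_b(s+r)\|\,dr,\qquad\delta=\omega_E^{-1/2}\|\nu\|_{L^2(s-1,s+1)}.
\end{gather*}
By Lemmas \ref{lem:compare} and \ref{lem:semi}\ref{semi:a}, for $l=1,2$ and $|r|,|r'|\leq R/\omega_E$ we have
\begin{align}\label{eq:move}
\big\|X_{\chi_E^lq_b}(s+r)-X_{\chi_E^lq_b^{r-r'}}(s+r')\big\|\leq C\delta .
\end{align}
Taking $r'=0$ and integrating over $r$ gives
$$\|D\tilde\Psi_s\|\leq\|Y_1\|+C\delta,\qquad\|Y_2\|\leq\|D\tilde\Psi_s\|+C\delta .$$
Furthermore, \eqref{eq:move} shows that
$$\br{X_{\chi_E^2q_b}(s+r),Q_b(s+r')}\qquad\text{and}\qquad\br{X_{\chi_Eq_b}(s+r),X_{\chi_Eq_b}(s+r')}$$
both lie within $C\delta\|Q_b(s+r')\|$ of $\br{\chi_E^2q_b^{r-r'}\tilde\Psi_{s+r'},q_b\tilde\Psi_{s+r'}}$. Integrating over $r$ and $r'$, we get $\|Y_1\|^2\leq\|Y_2\|\|Y_0\|+C\delta\mu$. These three inequalities combine to
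\begin{align}\label{eq:pointwise}
\|D\tilde\Psi_s\|^2\leq8\|Y_0\|^2+C(\delta^2+\delta\mu),
\end{align}
with $C$ independent of $E$ and $s$.

We integrate \eqref{eq:pointwise} over $s\in[1,t-1]$. By \eqref{eq:planch}, Young's inequality and Lemma \ref{lem:compare},
$$\int\|Y_0\|^2ds\leq\frac1{2\pi}\int|\hat f(\omega/\omega_E)|^2\|\hat Q_{b,t}(\omega)\|^2d\omega,\qquad\int(\delta^2+\delta\mu)\,ds\leq C\omega_E^{-1/2}M_t .$$
Now sum over $b,f,E$ and use \eqref{eq:mult}, \eqref{eq:obs}, and $\tilde H^{2/k}\leq E_0+2\sum_{E\geq E_0}E^{2/k}\chi_E^2$. This yields
$$\int_1^{t-1}\tilde H^{2/k}[\tilde\Psi_s]\,ds\leq(E_0+C)t+C\sum_b\int_1^\infty\|\hat Q_{b,t}(\omega)\|^2d\omega+\big(16\eps+C\omega_{E_0}^{-1/2}\big)M_t .$$
The constant $C$ is unaffected by increasing $E_0$, so we may assume $C\omega_{E_0}^{-1/2}\leq\eps$. By Proposition \ref{prop:emission}, the middle term is at most $\eps M_t+C'(1+t)$.

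For $s\leq t$, Proposition \ref{prop:emission} and Lemma \ref{lem:compare} give $\tilde H[\tilde\Psi_s]\leq C(H[\Psi_s]+\nu(s)^2)\leq CM_t$. Hence the intervals $[0,1]$ and $[t-1,t]$ contribute at most $CM_t^{2/k}\leq\eps M_t+C'$ to $\mathcal E_t$. Altogether,
$$\mathcal E_t\leq19\eps M_t+C_\eps(1+t).$$
Choosing $19\eps C_1\leq\frac12$ and using \eqref{eq:ME}, we find $\mathcal E_t+M_t\leq C(1+t)$.

Finally, $Z^*p_jZ-p_j$ is a sum of fields $\phi(u_b)$, which commute with $p_j$. As $4/k\leq1$, it follows that $G[\Psi_s]\leq G[\tilde\Psi_s]+C(1+\nu(s)^2)$, and the theorem follows.
\end{proof}

\section{Compactness of orbits}\label{sec:comp}

A trace class operator $\rho$ on $\cH$ defines a normal functional on $\cM_+$, whose norm we denote by $\|\rho\|_+$. The emitted radiation accumulates, so we cannot expect orbits to be compact in trace norm. We shall see that $\cM_+$ is almost insensitive to radiation emitted long ago.

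We identify $v\in L^2(\R,d\omega)$ with $\check v(x)=(2\pi)^{-1/2}\int e^{-i\omega x}v(\omega)\,d\omega$. Multiplication by $e^{it\omega}$ is then translation by $t$. By \eqref{eq:g}, convolution with $\check g_b$ is bounded from $L^2$ to $H^{1/2}$. Away from the origin, $\check g_b$ is smooth and all its derivatives decrease rapidly.

By \cite{CM}, there is a real $\zeta\in C_c^\infty((-\frac12,\frac32))$ such that the functions
$$\sqrt2\,\zeta(x-j)\cos\big(\pi(m+\tfrac12)(x-j)\big)\qquad(j\in\Z,~m=0,1,2,\ldots)$$
form an orthonormal basis of $L^2(\R)$. Placing them in the $b$-th component, we obtain an orthonormal basis $(e_{b,j,m})$ of $\fh$, whose elements we call \emph{modes}. The occupation of a mode $e$ in a density matrix $\rho$ is $n_e(\rho)=\Tr(\rho\,a^*(e)a(e))$.

For a set $I$ of modes, let $\Lambda_I$ be the channel that traces out these modes and replaces them by the vacuum. It sets their occupations to zero and does not change the others. If $\Pi_I$ projects onto the vacuum of the modes in $I$, then $\Lambda_I$ fixes $\Pi_I\rho\Pi_I$, and $\Tr(\rho(1-\Pi_I))\leq\sum_{e\in I}n_e(\rho)$. Hence
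\begin{align}\label{eq:reset}
\|\rho-\Lambda_I\rho\|_1\leq2\|\rho-\Pi_I\rho\Pi_I\|_1\leq4\Big(\sum_{e\in I}n_e(\rho)\Big)^{1/2}.
\end{align}

\subsection{Erasing outgoing modes}

Modes far to the left can be erased even when their occupation is large.

\begin{lem}\label{lem:erase}
Let $\rho$ be a density matrix on $\cH$ with $n_{e_{b,j,m}}(\rho)\leq C_0\br{j}^2$ for all $b,j,m$. Then, for every mode $e=e_{b,j,m}$ with $j\leq-5$,
$$\|\rho-\Lambda_{\{e\}}\rho\|_+\leq C\br{j}^{-2}\br{m}^{-2},$$
where $C$ depends on $\rho$ only through $C_0$.
\end{lem}
\begin{proof}
Let $\vartheta$ be a smooth real function which vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. Consider
$$t\mapsto\vartheta(t)\br{e,e^{it\omega}g_b}=\vartheta(t)\int e(x)\check g_b(x-t)\,dx .$$
On the support of the integrand, $t-x\geq c(\br{t}+\br{j})$. Integration by parts in $x$ shows that every Schwartz seminorm of this function is $O(\br{j}^{-3}\br{m}^{-2})$. By Lemma \ref{lem:shift}\ref{shift:a} and the continuity of $\kappa$, there are $v_1,v_2\in\fh$, with Schwartz seminorms of the same order, such that
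\begin{align}\label{eq:same}
W(ze)^*XW(ze)=W(v(z))^*XW(v(z))\qquad(X\in\cM_+,~z\in\C),
\end{align}
where $v(z)=(\re z)v_1+(\im z)v_2$. Let $\Theta=\phi(v_1)^2+\phi(v_2)^2$. For any density matrix $\rho'$ and any $v\in\fh$,
$$\Tr(\rho'\phi(v)^2)^{1/2}\leq\|v\|+2\sum_{e'}|\br{v,e'}|\,n_{e'}(\rho')^{1/2}.$$
The coefficients of a Schwartz function in our basis decrease rapidly. Therefore
\begin{align}\label{eq:Theta}
\Tr(\rho'\Theta)^{1/2}\leq C\br{j}^{-3}\br{m}^{-2}\qquad\text{for }\rho'=\rho\text{ and for }\rho'=\Lambda_{\{e\}}\rho .
\end{align}
As $\phi(v(z))^2\leq|z|^2\Theta$, equation \eqref{eq:same} implies that every positive trace class operator $\rho'$ satisfies
\begin{align}\label{eq:displace}
\|W(ze)\rho'W(ze)^*-\rho'\|_+\leq2|z|(\Tr\rho')^{1/2}\Tr(\rho'\Theta)^{1/2}.
\end{align}

Put $\rho_z=\Pi_{\{e\}}W(ze)^*\rho W(ze)\Pi_{\{e\}}$, and let $dz$ denote Lebesgue measure on $\C$ divided by $\pi$. The resolution of the identity by coherent states gives
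$$\int\rho_z\,dz=\Lambda_{\{e\}}\rho,\qquad\int|z|^2\Tr\rho_z\,dz=1+n_e(\rho).$$
Moreover, measuring a mode in coherent states and preparing the outcome is the same as adding Gaussian noise, a fact familiar from teleportation \cite{BrKi}:
$$\int W(ze)\rho_zW(ze)^*\,dz=\int W(ze)\rho W(ze)^*\exp(-|z|^2)\,dz .$$
Indeed, both channels act only on the mode $e$, and both duals multiply $W(ye)$ by $\exp(-|y|^2)$. Apply \eqref{eq:displace} under both integrals. By the Cauchy--Schwarz inequality,
$$\|\rho-\Lambda_{\{e\}}\rho\|_+\leq2(1+n_e(\rho))^{1/2}\Tr\big((\Lambda_{\{e\}}\rho)\Theta\big)^{1/2}+2\Tr(\rho\Theta)^{1/2},$$
and \eqref{eq:Theta} finishes the proof.
\end{proof}

\subsection{The compactness theorem}

Let $\Psi\in\cQ$ be a unit vector, and write $\rho_s=|\Psi_s\rangle\langle\Psi_s|$. Define
$$S_*=\Big\{s\geq0:~G[\Psi_s]+\sum_b\int_0^s\br{s-r}^{-2}\|Q_b(r)\|^2dr\leq C_*\Big\}.$$
By Theorem \ref{thm:diss} and Chebyshev's inequality, we can fix $C_*$ so that $S_*\cap[0,t]$ has measure at least $t/2$ for all $t\geq1$.

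\begin{lem}\label{lem:good}
The set $\{\rho_s:s\in S_*\}$ is totally bounded for $\|\cdot\|_+$.
\end{lem}
\begin{proof}
Abbreviate $n_{b,j,m}=n_{e_{b,j,m}}(\rho_s)$. We claim that, uniformly in $s\in S_*$,
\begin{align}\label{eq:occ}
\sum_m\br{m}\,n_{b,j,m}\leq C\br{j}^2,\qquad\lim_{J\to\infty}\sum_{j>J}\sum_mn_{b,j,m}=0 .
\end{align}
Let $A_0\in H^{1/2}(\R;\cH)$ correspond to $\omega\mapsto a_b(\omega)\Psi$, and let $F(y)=1_{[-s,0]}(y)Q_b(s+y)$. By \eqref{eq:pull},
$$n_{b,j,m}=\Big\|\int e_{b,j,m}(x)A_s(x)\,dx\Big\|^2,\qquad A_s=A_0(\cdot+s)-i\,\check g_b*F .$$
Expanding $\zeta_jA_s$ in a Fourier series of period $4$ shows that $\sum_m\br{m}n_{b,j,m}\leq C\|\zeta_jA_s\|_{H^{1/2}}^2$. We may treat the two summands of $A_s$ separately. The first contributes at most a constant to the first sum in \eqref{eq:occ}. By Bessel's inequality, it contributes at most $\int_J^\infty\|A_0\|^2$ to the second. For the other summand, the properties of $\check g_b$ give
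$$\|\zeta_j\,\check g_b*(1_{[l,l+1]}F)\|_{H^{1/2}}\leq C\br{j-l}^{-4}\|F\|_{L^2(l,l+1)}\qquad(l\in\Z).$$
The last norm vanishes for $l\geq0$. It is at most $C\br{l}$ for $l<0$, since $s\in S_*$. Hence $\|\zeta_j\,\check g_b*F\|_{H^{1/2}}$ is $O(\br{j})$ for all $j$, and $O(\br{j}^{-1})$ for $j\geq0$. This proves \eqref{eq:occ}.

For $J\geq5$, divide the modes into $I_-=\{j<-J\}$, the finite set $I_0=\{|j|\leq J,\,m\leq J^4\}$, and the remaining set $I_+$. Erase the modes of $I_-$ one at a time. Lemma \ref{lem:erase} applies at every step, with the same constant. Since $\rho_s$ has finite total occupation, the resulting sequence converges to $\Lambda_{I_-}\rho_s$ by \eqref{eq:reset}. Thus $\|\rho_s-\Lambda_{I_-}\rho_s\|_+\leq C/J$. By \eqref{eq:occ}, the total occupation of $I_+$ tends to zero as $J\to\infty$, uniformly in $s\in S_*$. So \eqref{eq:reset} gives
$$\lim_{J\to\infty}\sup_{s\in S_*}\|\rho_s-\Lambda_{I_-\cup I_+}\rho_s\|_+=0 .$$
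For fixed $J$, the density matrices $\Lambda_{I_-\cup I_+}\rho_s$ are supported on the range of $\Pi_{I_-\cup I_+}$. On this subspace $G+\sum_{e\in I_0}a^*(e)a(e)$ has compact resolvent, and its expectation is bounded for $s\in S_*$. These density matrices therefore lie in a set that is compact in trace norm.
\end{proof}

\begin{thm}\label{thm:compact}
For every normal functional $\varphi$ on $\cM_+$, the orbit $\{\varphi\circ\tau_t:t\geq0\}$ is relatively compact in norm.
\end{thm}
\begin{proof}
The maps $\varphi\mapsto\varphi_t:=\varphi\circ\tau_t$ form a strongly continuous contraction semigroup on the predual of $\cM_+$. The functionals with relatively compact orbit form a closed subspace. So we may assume that $\varphi$ is the state given by a unit vector $\Psi\in\cQ$.

Let $\eps>0$. By Lemma \ref{lem:good}, there is a measurable set $S\subseteq S_*$ of positive upper density with $\|\varphi_s-\varphi_{s'}\|\leq\eps$ for all $s,s'\in S$. We use the standard argument showing that $S-S$ has bounded gaps. The number of pairwise disjoint translates of $S$ is bounded, so there is a maximal disjoint family $S+t_1,\ldots,S+t_n$ with $t_l\geq0$. By maximality, every $t>\max_lt_l$ can be written as $t=t_l+s'-s$ with $s<s'$ in $S$. Fix $s_0\in S$. By contractivity,
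$$\|\varphi_{s_0+t}-\varphi_{s_0+t_l}\|\leq\|\varphi_{s_0+s'-s}-\varphi_{s'}\|+\|\varphi_{s'}-\varphi_{s_0}\|\leq\|\varphi_{s_0}-\varphi_s\|+\eps\leq2\eps .$$
Thus the orbit is covered by a compact initial segment and $n$ balls of radius $2\eps$.
\end{proof}

\section{The steady state}\label{sec:steady}

Irreducibility enters only through the next lemma.

\begin{lem}\label{lem:irr}
Let the system be irreducible, and let $X\in\cB(\cH_S)\otimes1$. Suppose that either $\tau_t(X)=e^{i\theta t}X$ for some $\theta\in\R$ and all $t\geq0$, or $X$ is a projection with $\tau_t(X)\geq X$ for all $t\geq0$. Then $X$ is a scalar.
\end{lem}
\begin{proof}
The operator $X$ commutes with $e^{-itT}$. By Proposition \ref{prop:dyn} and Trotter's formula, $e^{-itN}$ is the strong limit of $(e^{-itK/n}e^{-itT/n})^n$. In the first case it follows that
\begin{align}\label{eq:Neig}
e^{itN}Xe^{-itN}=e^{i\theta t}X\qquad(t\in\R).
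\end{align}
In the second case $e^{-itK}$, and hence $e^{-itN}$, preserves the range of $X$ for $t\geq0$. Since $N\geq1$, the function $(1-X)e^{-itN}X$ extends analytically to the lower half-plane, so it vanishes for all real $t$. Thus \eqref{eq:Neig} holds with $\theta=0$.

By \eqref{eq:Neig}, $X$ and $X^*$ preserve $\cQ$, and $N[\Phi,X\Psi]-N[X^*\Phi,\Psi]=\theta\br{\Phi,X\Psi}$ on $\cQ$. Let $\psi,\psi'\in\dom H^{1/2}$ and $\Phi=\psi\otimes\Omega$. The choice $\Psi=\psi'\otimes\Omega$ shows that $HX\supseteq X(H+\theta)$. The choice $\Psi=\psi'\otimes a^*(v)\Omega$, with $v$ a test function in the $b$-th component, shows that $X$ commutes with $q_b$. Therefore $X^*X$ and $XX^*$ commute with $H$ and all $q_b$, and are scalars. If $X\neq0$, then $H$ and $H+\theta$ are unitarily equivalent. As $H$ is bounded below, $\theta=0$, and $X$ is a scalar.
\end{proof}

We come to the main theorem.

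\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hypo}, and let the system be irreducible. Then there is a faithful normal state $\eta$ on $\cM_+$, invariant under $\tau_t$ for $t\geq0$, such that
$$\lim_{t\to\infty}\|\varphi\circ\tau_t-\eta\|=0$$
for every normal state $\varphi$ on $\cM_+$.
\end{thm}
\begin{proof}
\emph{Existence.} Let $\varphi^0$ be the state given by a unit vector $\psi\otimes\Omega$. By Theorem \ref{thm:compact}, the averages $\frac1t\int_0^t\varphi^0\circ\tau_s\,ds$ lie in a norm compact set. Let $\eta$ be a limit point as $t\to\infty$. It is a normal invariant state.

\emph{Faithfulness.} Let $P\in\cM_+$ be the support projection of $\eta$, and let $h\in C_c^\infty((0,\infty);\R^B)$. By \eqref{eq:intertwine} and Lemma \ref{lem:shift}\ref{shift:c}, for every $\eps>0$ there is $C$ with
$$\varphi^0\big(\tau_s\alpha_h(1-P)\big)=\varphi^0\big(\alpha_{h_s}\tau_s(1-P)\big)\leq C\varphi^0\big(\tau_s(1-P)\big)+\eps\qquad(s\geq0).$$
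Averaging over $s$ gives $\eta(\alpha_h(1-P))\leq\eps$. Hence $\alpha_h(P)\geq P$, and replacing $h$ by $-h$ gives equality. By Lemma \ref{lem:shift}\ref{shift:b}, $P\in\cB(\cH_S)\otimes1$. Invariance of $\eta$ implies $\tau_t(P)\geq P$, so $P=1$ by Lemma \ref{lem:irr}.

\emph{Eigenoperators.} Let $X\in\cM_+$ satisfy $\tau_t(X)=e^{i\theta t}X$ for $t\geq0$, where $\theta\in\R$. We show that $X$ is a scalar. Let $h$ be as above. By Kaplansky's theorem, $X$ is a strong limit of operators $X_0$ with $\|X_0\|\leq\|X\|$, each lying in $\cM_I$ for some bounded interval $I$. Each $X_0$ is fixed by $\alpha_{h_t}$ for large $t$. Applying Lemma \ref{lem:shift}\ref{shift:c} to $X-X_0$, we see that
$$Y_t:=\alpha_{h_t}(X)-X$$
tends to zero on all vectors $\psi'\otimes\Omega$ as $t\to\infty$. These vectors form a cyclic set for $\cM'$, so the bounded family $Y_t$ tends to zero strongly. By \eqref{eq:intertwine}, $\tau_t(Y_0)=e^{i\theta t}Y_t$. Therefore
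$$\eta(Y_0^*Y_0)=\eta(Y_t^*Y_t)\longrightarrow0 .$$
As $\eta$ is faithful, $\alpha_h(X)=X$. Lemmas \ref{lem:shift}\ref{shift:b} and \ref{lem:irr} now show that $X$ is a scalar.

\emph{Convergence.} We use the Jacobs--de Leeuw--Glicksberg theorem \cite[Theorem V.2.14]{EN}. It states that if a strongly continuous semigroup has relatively compact orbits, then the space is the direct sum of the vectors whose orbits tend to zero and the closed span of the eigenvectors with unimodular eigenvalues. By Theorem \ref{thm:compact}, it applies to the predual of $\cM_+$.

Let $\mu\neq0$ be a normal functional with $\mu\circ\tau_t=e^{i\theta t}\mu$. For $A\in\cM_+$, let $X$ be a $\sigma$-weak limit point of $\frac1t\int_0^te^{-i\theta s}\tau_s(A)\,ds$ as $t\to\infty$. Then $\tau_t(X)=e^{i\theta t}X$, so $X$ is a scalar, and $\mu(X)=\mu(A)$. Choosing $A$ with $\mu(A)\neq0$ shows that $\theta=0$. For arbitrary $A$ we then have $\eta(X)=\eta(A)$, and so $\mu(A)=\mu(1)\eta(A)$. Thus the eigenvectors span $\C\eta$. Every normal state $\varphi$ is therefore of the form $c\eta+\varphi'$ with $\|\varphi'\circ\tau_t\|\to0$, and evaluation at $1$ gives $c=1$.
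\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If the system is irreducible, restrict Theorem \ref{thm:main} to $\cB(\cH_S)\otimes1$. This gives a faithful density matrix $\rho_\infty$ and convergence in trace norm. Theorem \ref{thm:diss} and lower semicontinuity give $\Tr(\rho_\infty G)<\infty$. If the system is not irreducible, a nontrivial projection commutes with $H$ and all $q_b$. It then commutes with $N$ and $T$, hence with $K$. Its expectation is conserved, so no state attracts all initial states.
\end{proof}

Products $\tau_{t_1}(A_1)\cdots\tau_{t_n}(A_n)$ with $A_l\in\cB(\cH_S)$ and $t_l\geq0$ belong to $\cM_+$. So all time correlation functions converge, uniformly in $t_1,\ldots,t_n\geq0$. The emitted radiation can be included too. Let $\mathfrak A$ be the norm closure of $\bigcup_{s\geq0}\cM_{[-s,\infty)}$.

\begin{cor}
Under the assumptions of Theorem \ref{thm:main}, $(\tau_t)_{t\in\R}$ is a group of automorphisms of $\mathfrak A$. It has exactly one invariant state $\bar\eta$ whose restriction to $\cM_+$ is normal, and $\Tr(\rho\,\tau_t(A))\to\bar\eta(A)$ as $t\to\infty$ for all $A\in\mathfrak A$ and all density matrices $\rho$ on $\cH$.
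\end{cor}
\begin{proof}
For $s\geq0$ we have $\tau_s(\cM_{[-s,\infty)})=U_s^*\cM_+U_s=\cM_+$. Put $\bar\eta=\eta\circ\tau_s$ on $\cM_{[-s,\infty)}$ and apply Theorem \ref{thm:main}.
\end{proof}

\section{Applications}\label{sec:appl}

Let $\mathcal N$ be the von Neumann algebra on $\cH_S$ generated by $H$ and the $q_b$. Irreducibility means $\mathcal N=\cB(\cH_S)$. Let $\mathcal P$ be the algebra of real polynomials in $q$ that are affiliated with the abelian algebra $\mathcal N\cap L^\infty(\R^d)$.

\begin{lem}\label{lem:P}
If $q_j\in\mathcal P$, then $p_j$ is affiliated with $\mathcal N$, and $\partial_j^mV\in\mathcal P$ for all $m\geq1$. In particular, the system is irreducible if $q_1,\ldots,q_d\in\mathcal P$.
\end{lem}
\begin{proof}
Let $Y\in\mathcal N$ be a unitary preserving Schwartz space, such that $Y^*HY-H$ is essentially self-adjoint on that space. By Trotter's formula, the closure of this difference is affiliated with $\mathcal N$. For $Y=e^{iq_j}$ the difference is $p_j+\frac12$. We may therefore take $Y=e^{-iyp_j}$ with $y\in\R$, for which it is $\sum_{m=1}^ky^m\partial_j^mV/m!$. Linear combinations over $y$ isolate each term. Finally, the positions and momenta together act irreducibly.
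\end{proof}

\subsection{Chains and networks}

Consider a connected graph with vertices $1,\ldots,d$, and let
\begin{align}\label{eq:network}
V(q)=\sum_{\text{edges }\{j,l\},\,j<l}V_{jl}(q_l-q_j)+\sum_{j=1}^dV_j(q_j).
\end{align}
Mark the vertices to which a bath is attached. Whenever a marked vertex has exactly one unmarked neighbour, mark that neighbour too. Following \cite{CEHR}, we say that the baths \emph{control} the graph if all vertices end up marked. Examples are a chain with a bath at one or both ends, and a rectangular box in $\Z^n$ with baths on all sites of one face, or of two opposite faces.

\begin{thm}\label{thm:network}
Let $k\geq4$ be even. In \eqref{eq:network}, let each $V_{jl}$ be a real polynomial of degree $k$ with positive leading coefficient. Let the $V_j$ be real polynomials of degree at most $k$, whose coefficients of degree $k$ are nonnegative and not all zero. If the baths are as in Hypothesis \ref{hypo} and control the graph, then the conclusions of Theorems \ref{thm:chain} and \ref{thm:main} hold.
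\end{thm}
\begin{proof}
We have $V_\infty(x)=\sum c_{jl}(x_l-x_j)^k+\sum c_jx_j^k$ with $c_{jl}>0$ and $c_j\geq0$. This is positive for $x\neq0$, because the graph is connected and some $c_j$ is positive.

Let $x$ solve $\ddot x=-\nabla V_\infty(x)$ with all $x_b$ constant. We show by induction that $x_l$ is constant and $q_l\in\mathcal P$ for every marked vertex $l$. Let $l$ be the only unmarked neighbour of a marked vertex $j$. As $\partial_jV_\infty(x)=-\ddot x_j=0$, the function $(x_l-x_j)^{k-1}$ is constant, and hence so is $x_l$. By Lemma \ref{lem:P}, the affine function $\partial_j^{k-1}V$ lies in $\mathcal P$. Its coefficient of $q_l$ is nonzero, and all other coordinates occurring in it are marked. Hence $q_l\in\mathcal P$.

The system is thus irreducible, and $x$ is constant. By Euler's identity $kV_\infty(x)=x\cdot\nabla V_\infty(x)=0$, so $x=0$. Theorems \ref{thm:general} and \ref{thm:main} therefore apply.
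\end{proof}

Theorem \ref{thm:chain} is the case of a path, with the terms $U(q_1)$ and $U(-q_d)$ counted as pinning potentials.

\subsection{Multiple wells}

Suppose that a bath is attached to every coordinate. Then the condition on classical solutions follows from Euler's identity, and irreducibility from Lemma \ref{lem:P}. So Theorem \ref{thm:main} holds for every polynomial of degree $k\geq4$ whose leading part is positive away from the origin. This includes the double well $V(q)=(q^2-y^2)^2$, for any $y\in\R$, coupled to any finite number of Drude baths at arbitrary positive temperatures.

\appendix

\section{Construction of the dynamics}

We use the commutator theorem for forms, see \cite[Theorem X.36]{RS} and \cite{FaLa,Fr}. Let $N\geq1$ be self-adjoint, and let $A$ be a bounded symmetric form on $\dom N^{1/2}$ such that
\begin{align}\label{eq:comm}
|A[N\Phi,\Psi]-A[\Phi,N\Psi]|\leq c\|N^{1/2}\Phi\|\|N^{1/2}\Psi\|\qquad(\Phi,\Psi\in\dom N^{3/2}).
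\end{align}
Then $A$ defines an essentially self-adjoint operator on $\dom N$, and its unitary group satisfies $\|N^{1/2}e^{-itA}\Psi\|\leq e^{c|t|}\|N^{1/2}\Psi\|$.

\begin{proof}[Proof of Proposition \ref{prop:dyn}]
Let $w(\omega)=\br{\omega}-\omega$, so that $T=d\Gamma(w)$ and $0\leq T\leq2N_0$. We have $wg\in\fh$, because $w(\omega)=O(1/\omega)$ at $+\infty$ and $g$ decays exponentially at $-\infty$. The group $e^{isT}$ commutes with $N_0$, so
$$N[e^{isT}\Phi,\Psi]-N[\Phi,e^{-isT}\Psi]=I_{e^{-isw}g-g}[\Phi,e^{-isT}\Psi].$$
By \eqref{eq:relbound}, the right-hand side is at most $C|s|\|N^{1/2}\Phi\|\|N^{1/2}\Psi\|$ in modulus. Differentiating at $s=0$ gives \eqref{eq:comm} for $A=T$, and hence for $A=K=N-T$. This proves the statements preceding \ref{dyn:a}. The group $e^{-itK}$ is locally bounded and weakly continuous on $\cQ$, hence strongly continuous there. The identities in \ref{dyn:a} hold for $\Psi\in\dom N$, and extend to $\cQ$ by density.

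For \ref{dyn:b}, choose $\vartheta\in C_c^\infty((0,1))$ with $\vartheta\geq0$ and $\int\vartheta=1$. Let $K^\delta$ be defined like $K$, but with the form factors $g_b^\delta=\hat\vartheta(\delta\omega)g_b\in\fh$. Since $|g^\delta_b|\leq g_b$, all bounds above are uniform in $\delta>0$. The interaction $I^\delta=\sum_bq_b\phi(g_b^\delta)$ is a sum of commuting self-adjoint operators, and is bounded relative to $N_0^{1/2+1/k}$. Hence $\dom N_0$ is a core for $K^\delta$, on which $K^\delta=L+H+I^\delta$. By the Trotter--Chernoff formula, $e^{itL}e^{-itK^\delta}$ is a strong limit of products of the operators
$$e^{-itH/n}\qquad\text{and}\qquad\exp\Big(-\frac{it}n\sum_bq_b\phi(e^{ir\omega}g_b^\delta)\Big)\quad(0\leq r\leq t).$$
It therefore lies in $\cM_{[0,t+\delta]}$. For $\Phi,\Psi\in\cQ$, part \ref{dyn:a} gives the Duhamel formula
$$\br{e^{-itK^\delta}\Phi,\Psi_t}-\br{\Phi,\Psi}=i\int_0^tI_{g^\delta-g}[e^{-isK^\delta}\Phi,\Psi_s]\,ds .$$
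By \eqref{eq:relbound}, this tends to zero with $\delta$. So $e^{-itK^\delta}\to e^{-itK}$ weakly, and hence strongly. This proves \ref{dyn:b}.

For \ref{dyn:c}, let $v\in\fh$ be a Schwartz function and $v^s=e^{-is\omega}v$. The operators $W(v^s)=e^{-isL}W(v)e^{isL}$ preserve $\cQ$. By \ref{dyn:a} and \eqref{eq:Weyl}, for $\Phi,\Psi\in\cQ$,
$$\br{\Phi_t,W(v^t)\Psi_t}-\br{\Phi,W(v)\Psi}=2i\sum_b\int_0^t\im\br{v^s,g_b}\,\br{\Phi_s,W(v^s)q_b\Psi_s}\,ds .$$
Replace $v$ by $rv$ and by $irv$, differentiate at $r=0$, and use $2a(v)=\phi(v)+i\phi(iv)$. The result is
$$e^{itK}a(v^t)\Psi_t=a(v)\Psi-i\sum_b\int_0^t\br{v^s,g_b}\,Q_b(s)\,ds,$$
which is \eqref{eq:pull} tested against $v$.
\end{proof}

\end{document}
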